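\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Ph}{P_{\mathrm{hyp}}}
\newcommand{\Pv}{P_{\mathrm{var}}}
\newcommand{\oP}{\overline P}
\newcommand{\uP}{\underline P}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\title[Large deviations for generic symplectomorphisms]{The large deviation principle for the volume of a generic symplectomorphism}
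\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a closed connected symplectic manifold of arbitrary dimension. We prove that for a $C^1$-generic symplectomorphism $f$, the empirical measures of a point chosen according to the volume satisfy the full level-2 large deviation principle. No hyperbolicity, specification or uniqueness of equilibrium states is assumed. The rate function is the lower semi-continuous envelope of the defect in Ruelle's inequality, and the ergodic states carried by hyperbolic sets are dense in its graph. It vanishes on all invariant measures exactly when $f$ is not partially hyperbolic. In particular, the limiting log-moment generating function exists at every continuous function. The main step converts a set of finite orbits, about which only its volume is known, into a horseshoe of a nearby map with the same pressure. It rests on a connecting lemma, obtained from the isoperimetric inequality, which avoids $n$ given points and takes time $o(n)$.
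\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected symplectic manifold of dimension $2d$, let $m$ be its normalized volume, and let $\Symp^1(M)$ be the Baire space of symplectic $C^1$ diffeomorphisms of $M$. Let $C(M)$ denote the continuous real functions on $M$, and $\cM$ the Borel probability measures with the weak-$^*$ topology. For $f\in\Symp^1(M)$ we write $\cM^f$ for the invariant measures, $\sE^f$ for the ergodic ones and $h^f$ for the entropy map, and we put
\[
e^f_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{f^jx},\qquad S^f_n\ph=\sum_{j=0}^{n-1}\ph\circ f^j .
\]
The level-2 large deviation principle for the volume gives the exact exponential rate of $m\{x:e_n^f(x)\approx\mu\}$ for every $\mu\in\cM$.

There are two general routes to such a principle. One is the uniqueness of equilibrium states for a dense vector space of potentials (\cite{Kifer}). The other is the density of the ergodic states in the graph of the entropy map, known as property (D) (\cite{EKW}, \cite{Comman09}). Comman \cite{Comman17} showed that, for a finite upper semi-continuous entropy map, the two routes are essentially the same, and that both amount to a large deviation principle whose rate function is convex and has the ergodic states dense in its graph. These criteria take for granted that the limiting log-moment generating function exists and is given by a pressure. They also leave aside the question of how often they apply. Does a \emph{typical} smooth system satisfy the large deviation principle? If so, what is the rate function, and is it determined by the ergodic states?

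For the volume, the principle is classical under uniform hyperbolicity (\cite{OP}, \cite{Young}, \cite{Kifer}). Chung, Rivera-Letelier and Takahasi \cite{CRT} proved it for all smooth topologically exact interval maps with non-flat critical points. In higher dimensions there are a lower bound in terms of ergodic measures for $C^2$ diffeomorphisms (\cite{Young}), upper bounds for partially hyperbolic systems (\cite{AP}, \cite{CYZ}), and exact rates near the mean for systems modelled by towers (\cite{MN}, \cite{RY}). We know of no earlier result that gives matching bounds on a residual set of diffeomorphisms of a manifold of dimension at least two.

In this paper we answer the three questions for symplectic dynamics in the $C^1$ topology, on every manifold and in every dimension (Theorem~\ref{main}). Generically the principle holds, the rate function is the lower semi-continuous envelope of the sum of the positive Lyapunov exponents minus the entropy, and the ergodic states are dense in its graph. The difficulty lies in the upper bound. We obtain it by showing that whatever the volume achieves along a sequence of finite times is achieved for all times, and robustly, by a horseshoe of a nearby map (Theorem~\ref{perturb}).

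Section~\ref{prelim} fixes the notation and collects standard facts. Section~\ref{results} contains the statements and Section~\ref{proofs} the proofs. The other published theorems that we use are stated in Appendix~A.

\section{Preliminaries}\label{prelim}

\subsection{Pressures and large deviations}
Let $f\in\Symp^1(M)$. For $\mu\in\cM^f$ let $\chi^f(\mu)$ be the integral of the sum of the positive Lyapunov exponents. The spectrum is symmetric, so
\begin{equation}\label{chi}
\chi^f(\mu)=\inf_{N\ge1}\mu(\psi_N^f),\qquad \psi^f_N=\tfrac1N\log\|\wedge^dDf^N\|.
\end{equation}
Put $\Delta^f=\chi^f-h^f$ on $\cM^f$ and $\Delta^f=+\infty$ elsewhere on $\cM$. This function is convex. On $\cM^f$ it is bounded, and it is non-negative by Ruelle's inequality. We denote by $I^f$ its lower semi-continuous envelope. Let $\sH^f$ be the set of ergodic measures whose support is a uniformly hyperbolic set. For $\ph\in C(M)$ put
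\[
\Pv^f(\ph)=\sup_{\mu\in\cM^f}\{\mu(\ph)-\Delta^f(\mu)\},\qquad
\Ph^f(\ph)=\sup_{\nu\in\sH^f}\{\nu(\ph)-\Delta^f(\nu)\}.
\]
The first supremum may be restricted to $\sE^f$. Let $\uP^f(\ph)$ and $\oP^f(\ph)$ be the lower and upper limits of $\frac1n\log\int e^{S_n^f\ph}\,dm$. These four quantities are $1$-Lipschitz in $\ph$.

We say that the volume satisfies the \emph{large deviation principle} with lower semi-continuous rate function $I$ if, for all open $G\subset\cM$ and all closed $F\subset\cM$,
\[
\liminf_n\tfrac1n\log m\{e_n^f\in G\}\ge-\inf_GI,\qquad
\limsup_n\tfrac1n\log m\{e_n^f\in F\}\le-\inf_FI .
\]

\subsection{Hyperbolic sets}\label{hyp}
A Bowen ball of length $n$ centred on a hyperbolic set has volume $|\det Df^n|_{E^u}|^{-1}$, up to a factor $Ce^{\gamma n}$, where $\gamma\to0$ with the radius. This is the $C^1$ form of the volume lemma of \cite{BR}. Taking disjoint Bowen balls around typical points gives
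\begin{equation}\label{lower}
\liminf_n\tfrac1n\log m\{e_n^f\in G\}\ge-\Delta^f(\nu)\qquad(G\text{ open},\ \nu\in G\cap\sH^f),
\end{equation}
so $\Ph^f\le\uP^f$. When $f$ is Anosov, the volume lemma and the variational principle give $\oP^f=\Ph^f$. By the structural stability of hyperbolic sets, $f\mapsto\Ph^f(\ph)$ is lower semi-continuous.

We use the cone criterion in the following form. Let $B$ be a symplectic matrix whose $d$-th largest singular value $\sigma_d(B)$ exceeds $1$. Let $U(B)$ be the Lagrangian space spanned by its $d$ most expanded singular directions, let $U'(B)=BU(B)$, and put $D(B)=\|\wedge^dB\|$. For every $\theta>0$ there are $\kappa_\theta>1$ and $C_\theta$ such that, whenever
\begin{equation}\label{adm}
\sigma_d(B_j)\ge\kappa_\theta,\qquad\angle\big(U'(B_j),U(B_{j+1})^\perp\big)\ge\theta\qquad(j\in\Z),
\end{equation}
the following holds. A vector making an angle at least $\theta/2$ with $U(B_j)^\perp$ is at least doubled by $B_j$, and is sent within an angle $\theta/4$ of $U'(B_j)$. The same is true of the inverses. Hence the sequence $(B_j)$ is uniformly hyperbolic, and for bounded $(w_j)$ the equation $v_{j+1}=B_jv_j+w_j$ has a unique bounded solution, with $\sup|v_j|\le C_\theta\sup|w_j|$. No upper bound on $\|B_j\|$ is needed.

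\subsection{Partial hyperbolicity}\label{PH}
We call $f$ \emph{partially hyperbolic} if there is a dominated splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s\ne0$ uniformly contracted and $E^u\neq0$ uniformly expanded. This is an open condition, and it includes the Anosov case. For an adapted metric (\cite{Gourmelon}) there is $\lambda>1$ such that every thin enough cone field around $E^u$ is strictly invariant and expanded by more than $\lambda$, for all $g$ near $f$. We fix such a cone field. Under $f$, the planes of dimension $\dim E^u$ contained in it converge uniformly to $E^u$.

If the difference of two nearby points lies in the cone, it stays in the cone and grows by the factor $\lambda$ at each step, for as long as it is small. By Fubini's theorem there is therefore $\delta_*>0$ such that, for $g$ near $f$ and Borel $X$,
\begin{equation}\label{thin}
\operatorname{diam}g^j(X)\le\delta_*\ \text{ for }0\le j<n\quad\Longrightarrow\quad m(X)\le C\lambda^{-n}.
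\end{equation}
A \emph{$u$-disc} is an intrinsic ball in an immersed submanifold of dimension $\dim E^u$ tangent to the cone. We take the cone so thin, and $\delta_0$ so small, that $u$-discs of radius at most $3\delta_0$ are almost isometric to Euclidean balls, with intrinsic distance at most $\sqrt\lambda$ times the distance $\dist$ of $M$. The same statements hold for the inverse maps and for \emph{$s$-discs}.

\subsection{Local perturbations}\label{local}
All charts are translates of charts of a fixed finite Darboux atlas. We call $\Phi\in\Symp^1(M)$ \emph{$\eps$-small} if its $C^1$ distance to the identity is less than $\eps$. A product of $\eps$-small maps with disjoint supports is $\eps$-small. Cutting off Hamiltonians of degree at most two gives, for each $\eps$, constants $\beta>1$, $r_0>0$ and $C$ with the following property. For $z\in M$ and $r\le r_0$, a smooth $\eps$-small map $\Phi$, supported in $B(z,r)$ and with $\Lip(D\Phi)\le C/r$, can be chosen so as to do either of the following:
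\begin{itemize}
\item send $z$ to a given point at distance at most $r/\beta$ from $z$;
\item agree on $B(z,r/\beta)$, in a chart centred at $z$, with a given affine symplectic map $T$ satisfying $|T(0)|\le r/\beta$ and $\|DT-\Id\|\le1/\beta$.
\end{itemize}

\section{Results}\label{results}

\begin{theorem}\label{main}
There is a residual set $\mathcal R\subset\Symp^1(M)$ such that every $f\in\mathcal R$ has the following properties.
\begin{itemize}
\item[a)] The volume satisfies the large deviation principle in $\cM$ with the convex rate function $I^f$.
\item[b)] For every $\ph\in C(M)$ the limit
\[
P^f(\ph)=\lim_n\frac1n\log\int e^{S^f_n\ph}\,dm
\]
exists, and $P^f(\ph)=\Pv^f(\ph)=\Ph^f(\ph)$.
\item[c)] Every $\mu\in\cM^f$ is the limit of a sequence $(\nu_j)$ in $\sH^f$ such that
\[
I^f(\mu)=\lim_jI^f(\nu_j)=\lim_j\big(\chi^f(\nu_j)-h^f(\nu_j)\big).
\]
In particular, the graph of $I^f|_{\sE^f}$ is dense in the graph of $I^f|_{\cM^f}$.
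\item[d)] If $f$ is not partially hyperbolic, then $I^f$ vanishes on $\cM^f$. If $f$ is partially hyperbolic, then $I^f$ is bounded away from zero on the periodic measures.
\end{itemize}
\end{theorem}

The core of the proof is the following perturbation result. It puts no restriction on the dimension of the centre bundle or on the dynamics along it.

\begin{theorem}\label{perturb}
Let $f\in\Symp^1(M)$ be partially hyperbolic, with finitely many periodic points of each period. For every $\ph\in C(M)$, every $\gamma>0$ and every neighbourhood $\cU$ of $f$, there exist $g\in\cU$ and $\nu\in\sH^g$ such that
\[
h^g(\nu)-\chi^g(\nu)+\nu(\ph)\ \ge\ \limsup_n\frac1n\log\int e^{S^f_n\ph}\,dm-\gamma .
\]
\end{theorem}

A single residual set serves all observables and all weights.

\begin{corollary}\label{cor}
Let $f\in\mathcal R$ and $\psi\in C(M)$, and let $m_{\psi,n}$ be the probability measure proportional to $e^{S_n^f\psi}m$.
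\begin{itemize}
\item[1)] The laws of $e_n^f$ under $m_{\psi,n}$ satisfy the large deviation principle with rate function $\mu\mapsto I^f(\mu)-\mu(\psi)+P^f(\psi)$.
\item[2)] For all $\ph_1,\dots,\ph_r\in C(M)$, the laws of $\frac1n(S^f_n\ph_1,\dots,S^f_n\ph_r)$ under $m_{\psi,n}$ satisfy the large deviation principle in $\R^r$. The rate function is the Legendre--Fenchel transform of $t\mapsto P^f(\psi+\sum_it_i\ph_i)-P^f(\psi)$.
\end{itemize}
\end{corollary}

\begin{remark}
Parts a) and c) of Theorem~\ref{main} are the counterpart, for the volume, of condition $(v)$ in Theorem~1 of \cite{Comman17}. The rate function has the same form as the one found on the interval in \cite{CRT}. The envelope cannot be omitted: if $f\in\mathcal R$ is not partially hyperbolic, a hyperbolic periodic measure has $\Delta^f>0$ and $I^f=0$. In that case $P^f$ is not Gateaux differentiable at $0$, so the criterion of \cite{Kifer} does not apply.
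\end{remark}

\begin{remark}
We do not treat the $C^r$ topology for $r>1$, nor diffeomorphisms that only preserve a volume. The latter may have a dominated splitting without being partially hyperbolic, and then Lemma~\ref{isolate} below is not available.
\end{remark}

Let us explain where the difficulty of Theorem~\ref{perturb} lies. The orbits that dominate $\int e^{S_n\ph}dm$ need not be typical for any invariant measure. Nor can they be cut into shorter loops, because expansion gained at one time may be cancelled much later. They have to be closed in their entirety. The usual closing and connecting lemmas do not do this, since they discard an uncontrolled part of the orbit. We join the ends of $k$ such orbits cyclically, by paths of length $o(n)$ that leave the orbits untouched (Lemma~\ref{connect}). Such short paths have only $e^{o(n)}$ combinatorial types, so one perturbation works for a set of orbits of nearly full exponential weight. Averaging over translations at the $k$ junctions multiplies the $k$ volumes. The one exponential loss is paid once in $k$ passages, and is negligible for large $k$.

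Several ingredients come from earlier work. Lemma~\ref{pugh} is Pugh's lemma (\cite{PR}); we prove it by a minimization of the kind used in \cite{Forster} to put vectors in isotropic position. The shortcuts in Lemma~\ref{connect} are those of Hayashi \cite{Hayashi}. Their use in a topological tower to connect points of a conservative system is due to Bonatti and Crovisier \cite{BC}; what we add is the protected set and the bound on the time. Lemma~\ref{smooth} is Zehnder's argument \cite{Zehnder} with explicit bounds. Building a horseshoe from many returns to a small box goes back to Katok \cite{Katok}. Lemma~\ref{nonPH} combines Ma\~n\'e's exchange of expanded and contracted directions with the transitions of \cite{BDP}.

\begin{example}
Let $g_0$ be any symplectomorphism of a closed connected symplectic manifold $M_0$, for instance the identity or a standard map. Let $A$ be a linear Anosov map of $\mathbb T^2$ with determinant $1$. For large $j$, all symplectomorphisms near $A^j\times g_0$ are partially hyperbolic, and the generic ones satisfy the large deviation principle with a rate function that does not vanish identically on $\cM^f$. The two-sphere, on the other hand, carries no partially hyperbolic map. There the generic rate function is zero on $\cM^f$.
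\end{example}

\section{Proofs}\label{proofs}

The letters $c,C$ denote positive constants. They, and the terms $o(\cdot)$ and $O(\cdot)$, depend only on data fixed before $n$.

\begin{lemma}\label{convex}
If any two hyperbolic periodic orbits of $f$ are homoclinically related, then the closure of $\{(\nu,\Delta^f(\nu)):\nu\in\sH^f\}$ is convex.
\end{lemma}

\begin{proof}
Let $\nu_1,\nu_2\in\sH^f$. By shadowing, the support of $\nu_i$ is joined in both directions, by transverse heteroclinic orbits, to a nearby hyperbolic periodic orbit. These two periodic orbits are homoclinically related. Hence both supports lie in one compact chain transitive hyperbolic set $H$.

Let $\gamma>0$. For small $\delta$ and large $n$, the support of $\nu_i$ contains an $(n,3\delta)$-separated set of at least $e^{n(h^f(\nu_i)-\gamma)}$ points whose empirical measures are close to $\nu_i$ (\cite{Katok}). Concatenate these orbit segments, alternating $i=1,2$ and joining them by fine pseudo-orbits of $H$ of bounded length. Keeping a fixed proportion of each set, we may assume that the joining lengths do not depend on the segments chosen. Shadow the resulting pseudo-orbits within $\delta$. The uniform Bernoulli measure on the choices gives a measure $\nu\in\sH^f$. As $\gamma,\delta\to0$ and $n\to\infty$, it tends to $\frac12(\nu_1+\nu_2)$. If we keep exactly $\lceil e^{n(h^f(\nu_i)-2\gamma)}\rceil$ segments of type $i$, its entropy tends to the mean of the two entropies. Finally, near $H$ the function $\chi^f$ is the integral of the continuous function $\log|\det Df|_{E^u}|$. So the closure is midpoint convex, hence convex.
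\end{proof}

\begin{lemma}\label{lsc}
For each $\ph\in C(M)$, the map $g\mapsto\Pv^g(\ph)$ is lower semi-continuous at every point of a residual set.
\end{lemma}

\begin{proof}
Fix $N$ and a finite open cover $(O_i)$ of $M$, and put $u_g=\ph-\psi_N^g$. Let $p_n(g)$ be the minimum of $\sum_w\exp\sum_{j<n}\sup_{O_{w_j}}u_g$ over the families of words $w$ of length $n$ whose cylinders $\bigcap_jg^{-j}O_{w_j}$ cover $M$. A covering family remains one for nearby maps, so $p_n$ is upper semi-continuous. The same then holds for
\[
g\longmapsto\inf_n\tfrac1n\log p_n(g)-\max_i\operatorname{osc}_{O_i}u_g .
\]
The sequence $(p_n)$ is submultiplicative. By the description of pressure through open covers (\cite{Walters}, \S9.1), the quantity above is at most the topological pressure of $u_g$, and tends to it as the mesh of the cover tends to zero. By the variational principle and \eqref{chi}, $\Pv^g(\ph)$ is therefore the supremum of countably many upper semi-continuous functions of $g$. It is lower semi-continuous wherever they are all continuous.
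\end{proof}

\begin{lemma}\label{periodic}
Let $O$ be a periodic orbit of $g\in\Symp^1(M)$. Arbitrarily small perturbations of $g$ have a hyperbolic periodic orbit whose measure is arbitrarily close to that of $O$. If the derivative at the period of $O$ has finite order, the derivative at the period of the new orbit can be taken arbitrarily close to $\Id$.
\end{lemma}

\begin{proof}
We use Theorem~\ref{facts}(5). We may assume that the return map at a point of $O$ is linear in a chart, and has finite order on the sum $E$ of its eigenspaces of modulus one. In the second case of the statement the derivative need not be changed, and $E$ is the whole space. If $E=0$ there is nothing to prove. Otherwise a generic small vector of $E$ is a periodic point. Its derivative at the period is the identity on the symplectic space $E$, and is hyperbolic on the symplectic complement. A further small change of the derivative makes it hyperbolic.
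\end{proof}

\begin{lemma}\label{nonPH}
Suppose that $f$ is not a limit of partially hyperbolic maps. Let $\mu\in\sE^f$, $\ph\in C(M)$ and $\gamma>0$. Every neighbourhood $\cU$ of $f$ contains a map $g$ with $\Ph^g(\ph)\ge\mu(\ph)-\gamma$.
\end{lemma}

\begin{proof}
Choose $\eps>0$ so that, for maps near $f$, multiplying the derivatives along a periodic orbit by matrices $5\eps$-close to $\Id$ can be realized inside $\cU$. By Theorem~\ref{facts}(3) and Lemma~\ref{periodic}, a small perturbation has a hyperbolic periodic orbit $O$ on which $\ph$ has average greater than $\mu(\ph)-\gamma/2$. By Theorem~\ref{facts}(4) and Lemma~\ref{periodic}, a further small perturbation has a hyperbolic periodic point $p$ whose derivative at the period is $\eps$-close to $\Id$. Both properties are open. By Theorem~\ref{facts}(2) we may assume that $O$ and $p$ are homoclinically related.

Fix $L>\pi/\eps$. By shadowing there is a periodic orbit $O'$ that follows the orbit of $p$ very closely for $L$ periods, and spends so long near $O$ that the average of $\ph$ still exceeds $\mu(\ph)-\gamma/2$. In a chart at $p$, each of these $L$ periods has derivative $2\eps$-close to $\Id$. Write the derivative along the rest of $O'$ as $B=R_1DR_2$, where $R_1,R_2$ are unitary and $D$ is diagonal and symplectic. Let $\mathcal J$ be the standard complex structure, so that $D\mathcal J=\mathcal JD^{-1}$. Write the unitary matrix $R_2^{-1}\mathcal JR_1^{-1}$ as $e^Z$, with $Z$ skew-Hermitian and $\|Z\|\le\pi$. Replace each of the $L$ derivatives by $e^{Z/L}$. The derivative at the period of $O'$ becomes conjugate to $\mathcal JD$, whose square is $-\Id$. Lemma~\ref{periodic} now gives a hyperbolic periodic orbit with nearly the same average and arbitrarily small exponents.
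\end{proof}

\begin{lemma}\label{smooth}
Let $f\in\Symp^1(M)$. For small $R>0$ there are $f_R\in\Symp^1(M)$ such that $f_R\to f$ as $R\to0$, $\sup_x\dist(f_Rx,fx)\le CR$, and $\Lip(Df_R)\le C/R$.
\end{lemma}

\begin{proof}
The graph of $f$ is a Lagrangian $C^1$ submanifold of $M\times M$. Cover it by finitely many Darboux boxes in which it has an equation $p=dS(q)$ with $S$ of class $C^2$, in such a way that smaller boxes still cover it. In each box in turn, replace the current function $S$ by $S+\xi\cdot(S*\omega_R-S)$. Here $\omega_R$ is a mollifier at scale $R$, and $\xi$ is a cut-off function equal to $1$ on the smaller box.

Each replacement is $O(R)$ in the $C^1$ norm. It is $o(1)$ in the $C^2$ norm, because the current $S$ tends in $C^2$ to the original one. The new Hessian is $C/R$-Lipschitz where $\xi=1$. It is also $C/R$-Lipschitz wherever the old one was, after shrinking that region by $O(R)$. The final Lagrangian submanifold is the graph of the required map.
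\end{proof}

\begin{lemma}\textnormal{\textbf{(Pugh)}}\label{pugh}
Let $f\in\Symp^1(M)$ and $\eta>0$. There exist an integer $N$, a Riemannian metric with distance $d_*$ and balls $B_*$, numbers $r_1,c>0$ and a neighbourhood $\cV$ of $f$ with the following property. For $g\in\cV$, $r\le r_1$ and $a,b\in B_*(z,r)$, there are points $a=a_0,a_1,\dots,a_N=b$ and numbers $t_i\ge cr$ such that, for $0\le i<N$,
\[
\dist(g^ia_i,g^ia_{i+1})\le\eta t_i,\qquad B(g^ia_i,t_i)\subset g^i\big(B_*(z,4r)\big).
\]
\end{lemma}

\begin{proof}
Take $N\ge16d/\eta$. Put $T_i=Df^i(z)$ and $C_i=T_i^{-1}(T_i^{-1})^*$. Consider the function $\sum_{i<N}\log\tr(GC_i)$ on the positive symmetric operators $G$ of $T_zM$ with determinant $1$. It is proper. It is strictly convex along each curve $G^{1/2}e^{tZ}G^{1/2}$ with $Z\ne0$ symmetric and traceless. So it has a unique minimizer $G$, which depends continuously on $z$. The Lagrange condition reads
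\[
\sum_{i<N}\Pi_i=\Id,\qquad\text{where }\ \Pi_i=\frac{2d}N\,\frac{C_iG}{\tr(GC_i)} .
\]
Put $|v|_*^2=\langle Gv,v\rangle$. The $\Pi_i$ are self-adjoint and positive for this norm, so their partial sums have norm at most $1$. Let $s_i$ be the norm of $T_i^{-1}$ from $|\cdot|$ to $|\cdot|_*$. Its adjoint is $T_iC_iG$, and $s_i^2\le\tr(GC_i)$. Hence $|T_i\Pi_iv|\le2d|v|_*/(Ns_i)$.

In the linear model, where $z=0$, put $a_i=a+\sum_{j<i}\Pi_j(b-a)$ and $t_i=r/(2s_i)$. Then $|a_i|_*<3r$ and $|T_i(a_{i+1}-a_i)|\le\eta t_i/2$, and the ball of radius $2t_i$ about $T_ia_i$ lies in $T_iB_*(0,4r)$. Both conclusions hold with a factor $2$ to spare, uniformly in $z$. They therefore persist when $|\cdot|_*$ is replaced by a nearby smooth metric, and $T_i$ by $g^i$ read in exponential charts, for $g$ near $f$ and $r$ small.
\end{proof}

In Lemmas~\ref{connect}--\ref{cycle} we assume that $d\ge2$ and that $f$ is as in Theorem~\ref{perturb}.

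\begin{lemma}\label{connect}
For every $\eps>0$ there exist integers $N<J$, a finite set $\Sigma$, a number $\delta>0$, an open set $W_0$ and a neighbourhood $\cV$ of $f$ with the following properties.
\begin{itemize}
\item[$(i)$] Every $u$-disc or $s$-disc of radius $\delta_0$ has at least half of its volume at distance at least $2\delta$ from $\Sigma$.
\item[$(ii)$] If $g\in\cV$ and $\dist(x,\Sigma)\ge\delta$, then $g^jx\in W_0$ and $g^{-j'}x\in W_0$ for some $j,j'\in[N,J]$.
\item[$(iii)$] For every $A\ge1$ there is $A'$ such that the following holds for large $n$. Let $g\in\cV$, let $\Gamma\subset M$ have at most $n$ points, and let $a,b\in W_0$ be such that $g^ia$ and $g^ib$ are at distance at least $n^{-A}$ from $\Gamma$ for $0\le i<N$. Then there are $T\le n^{2/5}$ and an $\eps$-small map $\Phi$, with $\Lip(D\Phi)\le n^{A'}$, such that
\[
(g\circ\Phi)^T(a)=g^N(b).
\]
The map $\Phi$ is supported in at most $T$ balls. These balls, and the points $(g\circ\Phi)^t(a)$ for $0\le t<T$, are at distance at least $n^{-A'}$ from $\Gamma$.
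\end{itemize}
\end{lemma}

\begin{proof}
$\bullet$ \emph{The constants.} Let $\beta,r_0$ be as in \S\ref{local}. Let $Q$ be the constant, depending only on $d$, that is defined in the next step. Apply Lemma~\ref{pugh} with $\eta=(2\beta+2)^{-2Q}$. Decrease $r_1$ so that the numbers $t_i$ are less than $r_0$ and the $d_*$-balls of radius $r_1$ are almost Euclidean. Let $N'$ be given by Theorem~\ref{tower}, and let $\Sigma$ be the set of periodic points of period at most $N'$.

For small $\delta$, property $(i)$ holds and $K=\{x:\dist(x,\Sigma)\ge\delta\}$ is a connected smooth domain with $m(K)\ge0.9$. Moreover, for $g$ near $f$, a $g$-orbit that avoids $K$ follows one of the periodic orbits in $\Sigma$. By \eqref{thin},
\begin{equation}\label{escape}
m\{x:g^jx\notin K\text{ for }0\le j\le L\}\le C\lambda^{-L},
\end{equation}
and likewise for $g^{-1}$. Apply Theorem~\ref{tower} to $f^{N+N'}K\cup f^{-N-N'}K$, and put $J=N+2N'$. By compactness we obtain a finite union $W$ of small open balls, an open set $W_0$ with closure in $W$, and a neighbourhood $\cV$, such that $(ii)$ holds and $W,gW,\dots,g^NW$ are pairwise disjoint for all $g\in\cV$.

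\smallskip
$\bullet$ \emph{Chains.} Let $g,\Gamma,a,b$ be as in $(iii)$. Put
\[
\Gamma'=\bigcup_{0\le i<N}g^{-i}\Gamma,\qquad F=\Gamma'\cup\partial W,\qquad r(y)=\tfrac1{100}\min\{r_1,d_*(y,F)\}.
\]
Let $Z\subset W\setminus F$ be maximal subject to $d_*(z,z')\ge\frac14\min\{r(z),r(z')\}$ for $z\neq z'$. Put $B_z=B_*(z,r(z))$ and $B_z^+=B_*(z,4r(z))\subset W\setminus F$. Since $r$ is $\frac1{100}$-Lipschitz, each ball $B_*(y,r(y)/2)$ with $y\in W\setminus F$ lies in some $B_z$. Also, each $B_z^+$ meets at most $Q$ of the balls $B^+_{z'}$, itself included, where $Q$ depends only on $d$.

Let $E$ be the $\sigma$-neighbourhood of $F$, where $\sigma=n^{-2dA-5}$. A \emph{chain} of length $T$ from $y_0$ to $y_T'$ is a sequence of pairs $(y_t,y_t')$, $0\le t\le T$, of points outside $E$, such that $y_{t+1}=gy'_t$ and, for each $t$, either $y_t=y_t'$ or both points lie in one ball $B_z$.

\smallskip
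$\bullet$ \emph{There is a short chain from $a$ to $b$.} Let $R_t$ be the set of end points of chains from $a$ of length at most $t$, and put $v_t=m(R_t)$. The sets $R_t$ are Borel and increasing, and $v_0\ge cn^{-2dA}$. Put $L=\lceil\log^2n\rceil$ and $E^+=\bigcup_{0\le j\le L}g^{-j}E$. For large $n$,
\[
m(E^+)\le CL(n\sigma^{2d}+\sigma)\le n^{-2}v_0,
\]
and $g^j(R_t\setminus E^+)\subset R_{t+j}$ for $j\le L$. Suppose that $v_{t+L}\le0.6$, and put
\[
R=R_{t+L}\setminus E^+,\qquad u=m(R\cap K).
\]
By \eqref{escape}, nearly all of $R_t\setminus E^+$ enters $K$ within $L$ steps. Since $g$ preserves $m$, this gives $u\ge v_t/(3L)$.

For small $s$ let $S=\{y\in K\setminus R:\dist(y,R)<s\}$. The coarea formula and the relative isoperimetric inequality in $K$ give $m(S)\ge c_1su^{1-1/2d}$. Let $S'$ be obtained from $S$ by removing $E^+$ and the $C_1s$-neighbourhood of $\bigcup_{0\le j\le J}g^{-j}\Gamma'$, where $C_1$ is a large constant. That neighbourhood has volume at most $Cns^{2d}$. Choose
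\[
s=c_2\,u^{1/2d}\,n^{-1/(2d-1)},
\]
with $c_2$ so small that $Cns^{2d}\le\frac12c_1su^{1-1/2d}$. Since $2d-1\ge3$,
\[
m(S')\ge c\,u\,n^{-1/3}-m(E^+).
\]

Let $y\in S'$. Take $x\in R$ with $\dist(x,y)<s$, and $j\in[N,J]$ with $g^jy\in W_0$. If $C_1$ and $n$ are large, then $d_*(g^jx,g^jy)<r(g^jy)/2$. So a chain ending at $x$ can follow the orbit of $x$ up to $g^jx$, jump to $g^jy$, and continue to $g^Jy$. Thus $g^J(R\cup S')\subset R_{t+L+J}$. Since $R$ and $S'$ are disjoint,
\[
v_{t+L+J}\ge\big(1+c\,n^{-1/3}/L\big)\,v_t .
\]
It follows that $v_t>0.6$ for some $t\le Cn^{1/3}\log^5n$. The same argument applies, with $g^{-1}$, to the set of starting points of chains ending at $b$. That set then meets $g(R_t)$. Hence there is a chain from $a$ to $b$ of length at most $n^{2/5}-N$.

\smallskip
$\bullet$ \emph{Spreading the jumps.} Take a shortest chain from $a$ to $b$. Call $t$ a \emph{visit} if $y_t\in W$. The first and last times are visits, and distinct visits are more than $N$ apart. Label each visit by some $z$ with $y_t,y'_t\in B_z$. The labels are distinct, for otherwise the chain could be shortened.

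Prolong the chain by $gb,\dots,g^Nb$. At each visit $t$ apply Lemma~\ref{pugh} to $y_t,y_t'\in B_z$, and for $0\le i<N$ replace the pair at time $t+i$ by $(p,q)=(g^ia_i,g^ia_{i+1})$. We call this pair a \emph{jump at floor $i$}, and give it the weight $w=\eta t_i\ge\dist(p,q)$. We obtain a sequence of pairs leading from $a$ to $g^Nb$, in which $g$ sends the second point of each pair to the first point of the next. Its points in $g^iW$, for $i<N$, are exactly those of the jumps at floor $i$. In every other pair the two points are equal.

\smallskip
$\bullet$ \emph{Separating the jumps.} Suppose that a jump $(p,q)$ of weight $w$ and a later jump $(p',q')$ of weight $w'$ are at the same floor, and that $B(p,\beta w)$ meets $B(p',\beta w')$. Replace them, and everything between them, by the jump $(p,q')$ of weight $(\beta+1)(w+w')$. Repeat this as long as possible.

At any stage, a jump $(p,q)$ of weight $w$ at floor $i$ results from merging some number $k$ of original jumps. Let $\tau$ be the largest of their numbers $t_i$. Let $p_*$ and $z_*$ be the first point and the label of an original jump that attains it. By induction, $w\le(2\beta+2)^{k-1}\eta\tau$, and both $q$ and the first points of the $k$ original jumps are within $w$ of $p$. If $k\le2Q$, the choice of $\eta$ shows that these first points and the ball $B(p,\beta w)$ lie in
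\[
B(p_*,\tau)\subset g^iB^+_{z_*}.
\]
Then the $k$ balls $B_z^+$ given by their labels all meet $B^+_{z_*}$, so $k\le Q$. Hence $k$ never exceeds $Q$.

At the end the balls $B(p,\beta w)$ are pairwise disjoint, and none contains the first point of another pair. In each of them take an $\eps$-small map sending $p$ to $q$, and let $\Phi$ be the product of these maps. Then $(g\circ\Phi)^Ta=g^Nb$ with $T\le n^{2/5}$. Every label $z$ has $r(z)\ge c\sigma$, because $B_z\not\subset E$. So the balls have radius at least $c\sigma$, and lie at distance at least $c\sigma$ from $\Gamma$. The remaining points of the orbit are outside $E$. This proves $(iii)$.
\end{proof}

\begin{lemma}\label{isolate}
Let $\ph\in C(M)$ and $k\ge2$. For $l\in\Z/k\Z$ let $(\Sigma_l,\delta_l)$ satisfy property $(i)$ of Lemma~\ref{connect}. For every compact set $X\subset M$ and all large $n$ there is a compact set $\Xi\subset M^k$, of volume at least $e^{-o(n)}m(X)^k$, whose elements $(x^1,\dots,x^k)$ satisfy the following:
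\begin{itemize}
\item[$(i)$] $S_n^f\ph(x^l)\ge\min_XS^f_n\ph-o(n)$;
\item[$(ii)$] $f^nx^l$ and $x^{l+1}$ are at distance at least $\frac32\delta_l$ from $\Sigma_l$;
\item[$(iii)$] $\dist(f^jx^l,f^{j'}x^{l'})\ge n^{-8k-3}$ whenever $j\in\{0,n\}$, $0\le j'\le n$ and $(j,l)\ne(j',l')$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a $u$-disc \emph{admissible} if its first $n$ preimages are tangent to the cone. We first prove the following claim. \emph{Let $r\le\delta_0$, and let $X',Y$ be compact. If every admissible $u$-disc of radius $r$ centred in $f^nX'$ has at least half of its volume in $f^nY$, then $m(Y)\ge e^{-o(n)}m(X')$.}

Cover $M$ by finitely many boxes that are smoothly foliated by discs tangent to the cone, each foliation extending to a slightly larger box. One box contains a fixed proportion of $X'$. For a leaf $D$ of this box, take a maximal $r$-separated subset of $f^n(X'\cap D)$, for the intrinsic distance in the image of the extended leaf. The discs of radius $r$ about its points are admissible, and they cover $f^n(X'\cap D)$ with bounded multiplicity. The preimage at time $j$ of such a disc has diameter at most $2r\lambda^{j-n}$, and its tangent planes tend to $E^u$ as $j$ grows. By uniform continuity, the Jacobian of $f^n|_D$ varies by a factor $e^{o(n)}$ on the preimage at time $0$. Summing over the discs and integrating over the leaves proves the claim.

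Start from $X^k$ and make $4k$ modifications. Each concerns one of the $2k$ end points, say $f^nx^l$, and involves a radius $r$ and a closed condition on that end point. The new set consists of the tuples that satisfy the condition and are obtained from an old tuple by replacing $x^l$ with a point $x$ such that
\[
\dist(f^jx,f^jx^l)\le r\lambda^{j-n}\qquad(0\le j\le n).
\]
This changes $S^f_n\ph$ by $o(n)$. If the condition holds on half of each admissible disc of radius $r$, then by the claim and Fubini's theorem the volume is multiplied by at least $e^{-o(n)}$. For the end points $x^l$ we use $f^{-1}$ and $s$-discs in the same way.

In the first $2k$ modifications we take $r=\delta_0$, and require the end point to be at distance at least $2\delta_l$ from the relevant set $\Sigma_l$. The later modifications move that end point by $o(1)$. This gives $(ii)$.

In the $s$-th of the last $2k$ modifications we take $r=n^{-4s}$, and require the end point to be at distance at least $rn^{-2}$ from all the other points $f^{j'}x^{l'}$. Each index excludes a subset of the disc of diameter at most $Crn^{-2}$. This is clear when $l'\ne l$. When $l'=l$, two excluded points $y,y'$ satisfy
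\[
\dist(y,y')\le2rn^{-2}+\dist(f^{j'-n}y,f^{j'-n}y')\le2rn^{-2}+\lambda^{-1/2}\dist(y,y').
\]
So the excluded proportion of the disc is $O(1/n)$. The later modifications move every point by $O(rn^{-4})$. This gives $(iii)$.
\end{proof}

\begin{lemma}\label{cycle}
Let $\ph\in C(M)$, $k\ge2$ and $\ell\ge1$. Let $\cV$ be a neighbourhood of $f$, and let $\Lambda\ge2$ be a Lipschitz constant for its elements and their inverses. There is $A$ such that, for infinitely many $n$, there exist $g\in\cV$ and, for each $l\in\Z/k\Z$, an integer $n_l=n+O(\sqrt n)$, a compact set $X_l$ and a $g$-orbit segment $z^l_0,\dots,z^l_\ell$, with the following properties. Here $\varrho=\exp(-n^{3/5})$.
\begin{itemize}
\item[$(i)$] $\Lip(Dg)\le C\Lambda^{2n}$. The balls $B(z_i^l,2n^{-A})$ are pairwise disjoint, and $Dg$ has oscillation $o(1)$ on each of them.
\item[$(ii)$] $X_l\subset B(z_\ell^l,\varrho)$. For $x\in X_l$, the points $g^jx$ with $0<j<n_l-\ell$ lie outside the balls in $(i)$, and $g^{n_l-\ell+i}x\in B(z^{l+1}_i,\varrho)$ for $0\le i\le\ell$.
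\item[$(iii)$] $\sum_l\big(\log m(X_l)+\min_{X_l}S^g_{n_l}\ph\big)\ge kn\,\oP^f(\ph)-o(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
$\bullet$ \emph{The orbits.} Put $\cV_{k+1}=\cV$. For $l=k,\dots,1$ in turn, choose $\eps_l$ and a neighbourhood $\cV_l$ of $f$ such that $g\circ\Phi\in\cV_{l+1}$ whenever $g\in\cV_l$ and $\Phi$ is $\eps_l$-small. Shrink $\cV_l$ so that Lemma~\ref{connect} holds on it for $\eps_l$, with data $N_l,J_l,\Sigma_l,\delta_l,W_0^l$.

The integer part of $S_n^f\ph$ takes $O(n)$ values. So for infinitely many $n$ there is $s_n$ such that $X=\{S^f_n\ph\ge s_n\}$ satisfies
\[
\log m(X)+s_n\ge n\oP^f(\ph)-o(n).
\]
Let $\Xi$ be given by Lemma~\ref{isolate}, and let $g_0$ be given by Lemma~\ref{smooth} with $R=\Lambda^{-2n}$. For large $n$ we have $g_0\in\cV_1$. For a tuple in $\Xi$ put $x^l_j=g_0^jx^l$, $0\le j\le n$. These points are within $C\Lambda^{-n}$ of the points $f^jx^l$.

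We say that two sets are \emph{apart} if their distance is at least a fixed negative power of $n$. Each point $x_j^l$ with $j$ or $n-j$ bounded is apart from all the others. Indeed, iterate the pair until one of the two indices reaches $0$ or $n$, and use Lemma~\ref{isolate}$(iii)$. By Lemma~\ref{connect}$(ii)$ there are indices $b_l\in[n-J_l,n-N_l]$ and $a_{l+1}\in[2N_l,J_l+N_l]$ such that $x^l_{b_l}$ and $x^{l+1}_{a_{l+1}-N_l}$ lie in $W_0^l$.

\smallskip
$\bullet$ \emph{Closing one tuple.} For $l=1,\dots,k$ in turn, apply Lemma~\ref{connect}$(iii)$, with $2kn$ in place of $n$, to the map $g_{l-1}$ and the points $a=x^l_{b_l}$ and $b=x^{l+1}_{a_{l+1}-N_l}$. For $\Gamma$ take the connecting paths already built, together with all the points $x^{l'}_j$ other than $g_0^ia$ and $g_0^ib$, $0\le i<N_l$. These $2N_l$ points belonged to $\Gamma$ at all earlier steps. So $g_{l-1}=g_0$ on them, and they are apart from the present $\Gamma$. We obtain $g_l=g_{l-1}\circ\Phi_l\in\cV_{l+1}$ and a path of length $T_l\le\sqrt n$ from $x^l_{b_l}$ to $x^{l+1}_{a_{l+1}}$.

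The map $g_k$ has a periodic orbit made of these paths and of the \emph{retained points} $x^l_j$, $a_l\le j<b_l$. It agrees with $g_0$ outside at most $k\sqrt n$ balls, which are apart from the retained points. The \emph{markers} $x^l_{a_l+i}$, $0\le i\le\ell$, are apart from all the other points of the periodic orbit. All these estimates are uniform on $\Xi$.

\smallskip
$\bullet$ \emph{One map for many tuples.} Enclose each of the balls in a slightly larger one, still apart from the retained points, taken from a fixed family of $n^{O(1)}$ balls. Fix a partition of $M$ into $\exp O(n^{2/3})$ cells of diameter at most $\exp(-n^{2/3})$. The \emph{type} of a tuple consists of its enlarged balls, its indices $a_l,b_l$, and the cells containing the points $x^l_{a_l}$ and $x^l_{b_l}$. There are $e^{o(n)}$ types. So the tuples of some type form a set of outer measure at least $e^{-o(n)}m(X)^k$.

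Fix one tuple of this type. Let $g$ be its map $g_k$, let $z_i^l$ be its markers, and put $n_l=b_l-a_l+T_l$. Let $X_l$ be the closure of the set of points $x^l_{a_l+\ell}$, taken over all tuples of this type. Then $\prod_lm(X_l)\ge e^{-o(n)}m(X)^k$. For each of these tuples, $g=g_0$ at the retained points. After $x^l_{b_l}$, its $g$-orbit follows that of the fixed tuple for $T_l+\ell$ steps, at a distance at most $\Lambda^{\sqrt n+\ell}\exp(-n^{2/3})<\varrho$. Its markers are within the same distance of the $z^l_i$. Finally, $g=g_0$ near the markers, and $Dg_0\to Df$ uniformly. This gives $(i)$--$(iii)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{perturb}]
If $d=1$ then $f$ is Anosov, and the result follows from \S\ref{hyp}. Assume that $d\ge2$.

\smallskip
$\bullet$ \emph{The constants.} Shrink $\cU$ so that some $\Lambda\ge2$ is a Lipschitz constant for its elements and their inverses. Fix $k\geq 2$ with $24d\log\Lambda<k\gamma/2$. Choose $\eps$ and a neighbourhood $\cV$ of $f$ such that $\Psi\circ g\in\cU$ whenever $g\in\cV$ and $\Psi$ is $\eps$-small. Let $\beta$ be as in \S\ref{local}.

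For Lagrangian spaces $U,U'$, the space $e^{t\mathcal J}U'$ is transverse to $U^\perp$ for all but finitely many $t\in[0,1]$. By compactness there is $\theta>0$ such that, for all $U$ and $U'$, some unitary $R$ satisfies
\begin{equation}\label{rot}
\|R-\Id\|\le1/\beta,\qquad\angle(RU',U^\perp)\ge2\theta .
\end{equation}
Put $\kappa=1+1/\beta$, and choose $\ell$ with $\kappa^\ell\ge4\kappa_\theta$. Apply Lemma~\ref{cycle}, with $n$ large.

We work in charts centred at the points $z_i^l$. We shall define $g'=\Psi\circ g$, where $\Psi$ is a product of $\eps$-small maps $\Psi_i^l$. Each $\Psi_i^l$ is supported in $B(z^l_i,n^{-A})$ and is affine on $B(z_i^l,n^{-A}/\beta)$. By Lemma~\ref{cycle}$(ii)$, on the $\Lambda^{-3n}$-neighbourhood of $X_l$ we shall have
\[
G_l:=(g')^{n_l}=\Psi_\ell^{l+1}\,g\,\Psi^{l+1}_{\ell-1}\cdots g\,\Psi_0^{l+1}\,g^{n_l-\ell},
\]
and by the chain rule
\begin{equation}\label{lip}
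\Lip(DG_l)\le C\Lambda^{2n+2n_l}\le\Lambda^{5n}.
\end{equation}
We shall twice replace $X_l$ by a compact subset of relative volume at least $c/n$. This preserves Lemma~\ref{cycle}$(iii)$.

\smallskip
$\bullet$ \emph{Making each passage hyperbolic.} For $x\in X_l$, the singular value decomposition gives a Lagrangian space $V(x)$ in which $Dg^{n_l}(x)$ contracts no vector. Shrinking $X_l$, we may assume that the spaces $Dg^{n_l-\ell}(x)V(x)$ are within a small constant angle of one Lagrangian space $V_0$. For $i<\ell$ put $V_i=Dg^i(z_0^{l+1})V_0$. Near the origin, let $\Psi_i^{l+1}$ multiply $V_i$ by $\kappa$ and $V_i^\perp$ by $\kappa^{-1}$. Inserting these maps multiplies the restriction of $Dg^\ell(z_0^{l+1})$ to $V_0$ by exactly $\kappa^\ell$.

Near the origin, $\Psi_\ell^{l+1}$ will be an isometry $v\mapsto R_lv+t_l$, with $R_l$ unitary. If the constant angle above is small enough, Lemma~\ref{cycle}$(i)$ shows that $DG_l(x)$ expands $V(x)$ by at least $\kappa^\ell/2$. Hence
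\[
\sigma_d(DG_l(x))\ge2\kappa_\theta\qquad(x\in X_l).
\]
Take $R_l=\Id$ for the moment. Shrink $X_l$ again, so that $U(DG_l(x))$ and $U'(DG_l(x))$ are within $\theta/10$ of fixed spaces $U_l$ and $U'_l$, and so that $D(DG_l(x))\in[D_l,2D_l]$ for a fixed number $D_l$. Now choose $R_l$ by \eqref{rot}, with $U'=U'_l$ and $U=U_{l+1}$.

Then \eqref{adm} holds, with room to spare, for every sequence of derivatives taken in turn at points of $X_1,X_2,\dots,X_k,X_1,\dots$. Put $\rho=\Lambda^{-6n}$. By \eqref{lip}, moving these points by $O(\rho)$ changes the matrices by $o(1)$. So \eqref{adm} still holds, and $D(DG_l)$ stays in $[D_l/2,3D_l]$.

\smallskip
$\bullet$ \emph{Choosing the translations.} Write $G_l=G_l^0+t_l$. The sets $X_{l+1}$ and $G_l^0(X_l)$ lie in a ball $B(0,C\varrho)$. For Borel subsets $Y,Y'$ of this ball, the average of $m((Y+t)\cap Y')$ over $t\in B(0,2C\varrho)$ equals $m(Y)m(Y')/m(B(0,2C\varrho))$, which is at least $m(Y)m(Y')$. The maps $G_l$ preserve $m$. So we can choose $t_1,\dots,t_{k-1}$ in turn so that
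\[
m\{x\in X_1:\ G_l\cdots G_1x\in X_{l+1}\text{ for }1\le l<k\}\ge\prod_lm(X_l).
\]
This set contains a compact subset $Y$ such that $Y$ and $G_k^0G_{k-1}\cdots G_1(Y)$ both have diameter at most $\rho$, and
\begin{equation}\label{volY}
m(Y)\ge c\,\rho^{4d}\prod_lm(X_l).
\end{equation}
Choose $t_k$ so that $G=G_k\cdots G_1$ satisfies $|Gx-x'|\le2\rho$ for all $x,x'\in Y$. This completes the definition of $g'\in\cU$.

\smallskip
$\bullet$ \emph{Counting.} Put $C_0=4C_\theta$. Call $x,x'\in Y$ \emph{neighbours} if
\[
|G_l\cdots G_1x-G_l\cdots G_1x'|\le2C_0\rho\qquad(0\le l<k).
\]
We claim that the set $Y_x$ of neighbours of $x$ has volume at most $C/\prod_lD_l$. Let $B_1,\dots,B_k$ be the derivatives of $G_1,\dots,G_k$ along the orbit of $x$, and let $\Pi$ be an affine plane parallel to $U(B_1)$. By \eqref{lip}, the successive differences between the orbits of two points of $Y_x\cap\Pi$ satisfy $v_l=B_lv_{l-1}+o(|v_{l-1}|)$. By \S\ref{hyp}, $v_k$ is non-zero and within an angle $\theta/2$ of $U'(B_k)$. So $G$, followed by the orthogonal projection onto $U'(B_k)$, is injective on $Y_x\cap\Pi$. The successive tangent planes make angles at least $\theta/2$ with the spaces $U(B_l)^\perp$, so the Jacobian of this map is at least $c\prod_lD_l$. Its image is bounded. Hence $Y_x\cap\Pi$ has $d$-dimensional volume at most $C/\prod_lD_l$, and Fubini's theorem proves the claim.

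Let $S\subset Y$ be a maximal set in which no two points are neighbours. Then
\begin{equation}\label{count}
\#S\ge c\,m(Y)\prod_lD_l .
\end{equation}

\smallskip
$\bullet$ \emph{The horseshoe.} A word in $S^\Z$ determines a $2\rho$-pseudo-orbit $(p_j)$ of the periodic sequence of maps $(G_j)$. A true orbit $(p_j+v_j)$ is a solution of
\[
v_{j+1}=DG_j(p_j)v_j+w_j+\omega_j(v_j),\qquad|w_j|\le2\rho,\quad\omega_j(0)=0.
\]
By \eqref{lip}, $\Lip(\omega_j)=o(1)$ on the ball of radius $C_0\rho$. By \S\ref{hyp} and the contraction principle, there is a unique solution with $\sup|v_j|\le C_0\rho$, and it depends continuously on the word. Distinct words give distinct orbits, by the choice of $S$. The derivatives along these orbits satisfy \eqref{adm}. So, with $\bar n=\sum_ln_l$, the map $(g')^{\bar n}$ has a hyperbolic set conjugate to the full shift on $S$.

Average the uniform Bernoulli measure over $\bar n$ iterates of $g'$. This gives $\nu\in\sH^{g'}$ with
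\[
\bar n\,h^{g'}(\nu)=\log\#S,\quad\ \bar n\,\chi^{g'}(\nu)\le\sum_l\log(3D_l),\quad\ \bar n\,\nu(\ph)\ge\sum_l\min_{X_l}S^g_{n_l}\ph-o(n).
\]
By \eqref{volY}, \eqref{count} and Lemma~\ref{cycle}$(iii)$,
\[
\bar n\big(h^{g'}(\nu)-\chi^{g'}(\nu)+\nu(\ph)\big)\ge kn\,\oP^f(\ph)-24dn\log\Lambda-o(n).
\]
Since $\bar n=kn+O(\sqrt n)$, the choice of $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a countable dense set $\mathcal D\subset C(M)$. Let $\mathcal R$ be the set of maps $f$ such that:
\begin{itemize}
\item $f$ has the generic properties in Theorem~\ref{facts}(1) and (2);
\item $f$ is not on the boundary of the open set of partially hyperbolic maps;
\item for each $\ph\in\mathcal D$, the map $g\mapsto\Ph^g(\ph)$ is continuous at $f$, and the map $g\mapsto\Pv^g(\ph)$ is lower semi-continuous at $f$.
\end{itemize}
By \S\ref{hyp} and Lemma~\ref{lsc}, this set is residual. Let $f\in\mathcal R$.

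\smallskip
$\bullet$ \emph{Proof of b).} It suffices to consider $\ph\in\mathcal D$. We know that $\Ph^f\le\uP^f\le\oP^f$ and $\Ph^f\le\Pv^f$.

Suppose that $f$ is not partially hyperbolic. Lemma~\ref{nonPH} and the continuity at $f$ give $\Ph^f(\ph)\ge\max_{\cM^f}\mu(\ph)$. This maximum is an upper bound for both $\oP^f(\ph)$ and $\Pv^f(\ph)$. So all four quantities are equal to it.

Suppose that $f$ is partially hyperbolic. Theorem~\ref{perturb} and the continuity at $f$ give $\oP^f(\ph)\le\Ph^f(\ph)$. By Theorem~\ref{facts}(1) there are smooth partially hyperbolic maps $g_j\to f$ with finitely many periodic points of each period. Theorem~\ref{young} gives $\Pv^{g_j}(\ph)\le\uP^{g_j}(\ph)$. Theorem~\ref{perturb}, applied to $g_j$, then gives maps $g'_j\to f$ with $\Ph^{g_j'}(\ph)\ge\Pv^{g_j}(\ph)-1/j$. Therefore
\[
\Pv^f(\ph)\le\liminf_j\Pv^{g_j}(\ph)\le\lim_j\Ph^{g'_j}(\ph)=\Ph^f(\ph).
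\]

\smallskip
$\bullet$ \emph{Proof of c).} Let $I_0$ be the lower semi-continuous envelope of the function equal to $\Delta^f$ on $\sH^f$ and to $+\infty$ elsewhere. It is convex, by Lemma~\ref{convex}. The convex lower semi-continuous functions $I_0$ and $I^f$ have Legendre--Fenchel transforms $\Ph^f$ and $\Pv^f$. By b) and the Fenchel--Moreau theorem,
\begin{equation}\label{dual}
I_0(\mu)=I^f(\mu)=\sup_{\ph\in C(M)}\{\mu(\ph)-P^f(\ph)\}.
\end{equation}
So for $\mu\in\cM^f$ there are $\nu_j\to\mu$ in $\sH^f$ with $\Delta^f(\nu_j)\to I^f(\mu)$. Since $I^f\le\Delta^f$ and $I^f$ is lower semi-continuous, $I^f(\nu_j)\to I^f(\mu)$ as well.

\smallskip
$\bullet$ \emph{Proof of a).} The lower bound follows from \eqref{lower} and c). Since $\cM$ is compact, the upper bound follows from \eqref{dual} and Chebyshev's inequality (\cite{DZ}, Theorem~4.5.3).

\smallskip
$\bullet$ \emph{Proof of d).} If $f$ is not partially hyperbolic, we have seen that $P^f(\ph)=\max_{\cM^f}\mu(\ph)$. By \eqref{dual}, $I^f=0$ on $\cM^f$.

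Let $f$ be partially hyperbolic, and let $\mu$ be carried by a periodic orbit $O$. Let $V$ be a union of small balls about the points of $O$, and partition $M\setminus V$ into finitely many sets of diameter at most $\delta_*$. Given a set of $i$ times spent outside $V$, there are at most $C^{i+1}$ itineraries of length $n$. By \eqref{thin}, each of them has volume at most $C\lambda^{-n}$. Take $\ph\le0$ equal to $0$ on $O$ and to $-t$ outside $V$. Then
\[
\int e^{S^f_n\ph}dm\le C\lambda^{-n}(1+Ce^{-t})^n .
\]
Letting $t\to\infty$ in \eqref{dual} gives $I^f(\mu)\ge\log\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The density of $m_{\psi,n}$ is proportional to $\exp(n\,e_n^f(\psi))$, and $\mu\mapsto\mu(\psi)$ is bounded and continuous. So 1) follows from Theorem~\ref{main} and Varadhan's theorem (\cite{DZ}, \S4.3). The contraction principle then gives 2), with a convex rate function. This function is the stated transform by \cite{DZ}, Theorem~4.5.10.
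\end{proof}

\appendix
\section{}

We state here the results from the literature that are used above.

\begin{theorem}\label{facts}
The following statements hold in $\Symp^1(M)$.
\begin{itemize}
\item[(1)] \textnormal{(\cite{Robinson}, \cite{Zehnder})} A generic map has finitely many periodic points of each period. The $C^\infty$ maps with this property are dense.
\item[(2)] \textnormal{(\cite{ABC})} For a generic map, $M$ is a homoclinic class, and any two hyperbolic periodic orbits are homoclinically related.
\item[(3)] \textnormal{(Ma\~n\'e's ergodic closing lemma, in the form of \cite{Arnaud})} If $\mu\in\sE^f$, then arbitrarily small perturbations of $f$ have periodic measures arbitrarily close to $\mu$.
\item[(4)] \textnormal{(\cite{HT}; \cite{CH}, Proposition~3.1)} If $f$ is not a limit of partially hyperbolic maps, then arbitrarily small perturbations of $f$ have a periodic point whose derivative at the period is the identity.
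\item[(5)] \textnormal{(\cite{BCF}, Theorem~3.1 and Proposition~4.1)} A symplectic change, of small size $\eps$, of the derivatives along a periodic orbit is realized by a perturbation of size $2\eps$ that keeps the orbit and is linear in charts near it. An arbitrarily small change makes the eigenvalues at the period distinct, with arguments in $\pi\mathbb Q$.
\end{itemize}
\end{theorem}

The second assertion in (2) is the usual consequence of the first. Transitivity and the connecting lemma create heteroclinic intersections (\cite{CH}, \S2.2). These can be made transverse, hence persistent, because all stable and unstable manifolds have dimension $d$.

\begin{theorem}\textnormal{\textbf{(Bonatti--Crovisier)}}\label{tower}
For every $N$ there is $N'$ with the following property. Let $f$ be a diffeomorphism of $M$, and let $K$ be a compact set containing no periodic point of period at most $N'$. Then there is an open set $W$ such that $\overline W,f\overline W,\dots,f^N\overline W$ are pairwise disjoint and $K\subset\bigcup_{|i|\le N'}f^iW$.
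\end{theorem}

This is Lemme~3.7 of \cite{BC}, applied successively to the members of a finite cover of $K$; see also \cite{Gutman}, \S6.

\begin{theorem}\textnormal{\textbf{(Young)}}\label{young}
Let $g$ be a $C^2$ diffeomorphism of $M$, let $\nu$ be an ergodic measure, and let $\ph\in C(M)$ and $s<\nu(\ph)$. Then
\[
\liminf_n\frac1n\log m\{S^g_n\ph>sn\}\ge h^g(\nu)-\chi^g(\nu).
\]
\end{theorem}

See \cite{Young}. The underlying estimate on the volume of Bowen balls is also proved in \cite{DWY}, \S4.

\end{document}
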